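\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{priortheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\FillRad}{FillRad}
\title[Intrinsic filling estimates]{Intrinsic Filling Estimates for Mean Convex Hypersurfaces}
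\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed embedded hypersurface of $\R^{n+1}$ with mean
curvature $H\ge1$ has filling radius at most $C(n)$ in its intrinsic
metric $g$. This is the mean curvature counterpart of Gromov's filling
radius conjecture. If only $H>0$, the bound holds for the metric $H^2g$.
It follows from an extension theorem: a map $f$ from the hypersurface to
a finite-dimensional normed space with $\|df\|\le H$ extends over the
enclosed domain within distance $C(n)$ of its image. As applications, we
obtain a systolic inequality and show that sufficiently contracting maps
to any closed manifold extend over the domain. The proof rests on a local
estimate for mean curvature flow that needs no curvature or area bound on
the initial hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and objectives}
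A positive lower curvature bound tends to make a manifold small in some
directions. For scalar curvature, the model statement is Gromov's
conjecture that $\mathrm{Scal}\ge1$ bounds the filling radius and the
Urysohn width \cite{G17}; a proof was recently announced in \cite{OA}.
In \cite{G18,G19}, Gromov proposed a parallel theory for boundaries with
mean curvature bounded below. He asked how such a bound restricts the
Riemannian geometry of the boundary itself
\cite[Problems A and A$_1$]{G18}, and noted that this is already
significant for Euclidean domains.

The difficulty lies in the choice of distance. Comparison with spheres
controls a mean convex hypersurface in the Euclidean distance. Width
estimates for the enclosed domain, such as that of Wang--Zhu \cite{WZ},
allow paths through the domain, and so does a scalar curvature theorem
applied to its double. The intrinsic distance can be far larger
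\cite[Section~1]{G19}. The basic intrinsic result is Gromov's bound for
the hyperspherical radius, proved with Dirac operators; see \cite{BTW,JW}
for recent extensions. The hyperspherical radius is at most a constant
multiple of the filling radius. To our knowledge, whether the filling
radius itself is bounded has remained open.

In this paper we prove this bound for Euclidean hypersurfaces in every
dimension. We fill the hypersurface by mean curvature flow, so we need
estimates that do not depend on its initial curvature. The key idea comes
from Cheng \cite{Cheng}, who refined Langford's local Huisken--Stampacchia
iteration \cite{Langford}. Cheng observed that a damping term $H^2v^2$ in
the localized energy inequality of a bounded pinching quantity gains two
powers of $H$. One low moment of $H$ then controls all the moments
required. For an embedded mean convex flow such a moment is always
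available, because $\iint H$ is the volume swept out.

\subsection{Intrinsic filling estimates}
Throughout, $Y^n\subset\R^{n+1}$ is a smooth, closed, connected, embedded
hypersurface. It bounds a domain $\Omega$ and has induced metric $g$,
outward normal $\nu$, shape operator $A=D\nu$ and mean curvature
$H=\tr A>0$. The result of Gromov mentioned above reads as follows.

\begin{priortheorem}[Gromov \cite{G18,G19}]
If $H\ge n$, then every Lipschitz map from $Y$ to the unit sphere
$\mathbb S^n$ that strictly decreases the lengths of curves has degree
zero.
\end{priortheorem}

A Riemannian metric on $Y$ with distance $d$ defines an isometric
embedding $\iota(y)=d(y,\cdot)$ of $Y$ into the space $L^\infty(Y)$ of
bounded Borel functions. Its filling radius \cite{G83} is the infimum of
the numbers $r$ such that $\iota_*[Y]$ vanishes in the integral homology
of the $r$-neighborhood of $\iota(Y)$.

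\begin{theorem}\label{thm:fill}
There is a constant $C(n)$ such that
\[
 \FillRad(Y,H^2g)\le C(n),\qquad
 \FillRad(Y,g)\le\frac{C(n)}{\min_YH}.
\]
\end{theorem}

The filling is a continuous image of the domain itself. This is the
content of our main result.

\begin{theorem}\label{thm:main}
Let $\cB$ be a finite-dimensional normed space, and let $f:Y\to\cB$ be a
smooth map whose differential has operator norm $\|df\|\le H$. Then $f$
has a continuous extension $F:\overline\Omega\to\cB$ with
\[
 \dist\bigl(F(x),f(Y)\bigr)\le C(n)\qquad(x\in\overline\Omega).
\]
The constant does not depend on $\cB$ or on its dimension.
\end{theorem}

\begin{corollary}\label{cor:top}
\leavevmode
\begin{enumerate}
\item The kernel of $\pi_1(Y)\to\pi_1(\overline\Omega)$ is normally
generated by closed curves $\gamma$ with $\int_\gamma H\,ds\le C(n)$.
In particular, if the kernel is nontrivial, then the systole of $(Y,g)$
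is at most $C(n)/\min H$.
\item For every closed Riemannian manifold $T$ there is
$\varepsilon=\varepsilon(n,T)>0$ such that each smooth map $f:Y\to T$ with
$\|df\|\le\varepsilon H$ extends continuously to $\overline\Omega$.
For unit spheres $T$ of any dimension, $\varepsilon$ depends only on $n$.
\end{enumerate}
\end{corollary}

\begin{remark}
For $T=\mathbb S^n$, part (2) gives Gromov's theorem with a worse
constant, by a Euclidean argument of the kind requested in
\cite[Question~1]{G19}. It also detects much more than the degree. If
$\Omega$ is contractible, for instance, every such map is null-homotopic,
whatever the target. Embeddedness is necessary, since finite covers of a
mean convex torus in $\R^3$ are arbitrarily large \cite[Section~1]{G18}.

Theorem~\ref{thm:fill} is our formulation of Gromov's problem for the
filling radius; we do not know a place where he displays this inequality.
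Our constants come partly from compactness and are not explicit. We do not
treat general fill-ins of nonnegative scalar curvature.
\end{remark}

\subsection{A local estimate for mean curvature flow}
Along a flow, $\partial_t$ denotes the normal time derivative and
$\Box=\partial_t-\Delta$. Differential inequalities for Lipschitz
functions are meant distributionally. We use Cheng's bootstrap in the
following form.

\begin{theorem}\label{thm:local}
Fix $m\ge2$, $K\ge1$ and $\Lambda\ge16$, and set $r=\Lambda^{-1/4}$. Let
$M_t\subset\R^{m+1}$, $-r^2<t\le0$, be a smooth family of pairwise disjoint
compact embedded hypersurfaces, possibly with boundary, moving by mean
curvature with $H>0$. Let $G$ be a locally Lipschitz function on the flow,
with $0\le G\le K$, that vanishes near the boundary. Suppose that on
$\{G>0\}$ there are a locally bounded measurable function $\cD$, a locally
Lipschitz function $\phi$ and a smooth tangent field $Z$ such that
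\begin{gather}
 \Box G\le-\cD/K,\label{eq:hypA}\\
 |A|^2\le\Lambda H^2\le K\cD+\Div Z-\partial_t\phi,\label{eq:hypB}\\
 |\phi|\le K,\qquad
 |\nabla\log H|^2+|\nabla\phi|^2+|Z|^2\le K\cD.\label{eq:hypC}
\end{gather}
Then $G(x_0,0)\le C\Lambda^{-c}$ whenever $H(x_0,0)=1$, where $C,c>0$
depend only on $m$ and $K$.
\end{theorem}

Condition \eqref{eq:hypB} takes the place of the geometric Poincar\'e
inequality in \cite{Cheng,Langford}. The constants in those papers depend
on a bound for $|A|/H$. Here that ratio may be as large as
$\sqrt\Lambda$, and the theorem will be used to bound it.

Section~\ref{sec:prelim} lists the standard facts that we need.
Theorem~\ref{thm:local} is proved in Section~\ref{sec:local}, and
Theorem~\ref{thm:main} in Section~\ref{sec:main}. In
Section~\ref{sec:appl} we deduce Theorem~\ref{thm:fill} and
Corollary~\ref{cor:top}.

\section{Preliminaries}\label{sec:prelim}

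Under mean curvature flow we have $\partial_t\nu=\nabla H$ and
\begin{equation}\label{eq:evol}
 \Box H=|A|^2H,\qquad \Box\nu=|A|^2\nu,\qquad
 \Box|A|^2=2|A|^4-2|\nabla A|^2 .
\end{equation}
Suppose that $\Box\varphi=0$. Bochner's formula, together with
$\partial_tg=-2HA$ and $\Ric=HA-A^2$, gives
\begin{equation}\label{eq:bochner}
 \Box|\nabla\varphi|=\bigl(|Av|^2-|\nabla v|^2\bigr)|\nabla\varphi|,
 \qquad v=\nabla\varphi/|\nabla\varphi|,
\end{equation}
wherever $\nabla\varphi\ne0$. Thus $|\nabla\varphi|/H$ obeys the maximum
principle. We write $P_r=B_r(x_0)\times(-r^2,0]$, and integrate over
hypersurfaces with respect to area.

\begin{proposition}[Mean value inequality {\cite[Chapter~4]{Ecker}}]
\label{prop:mean}
Let $u\ge0$ be a locally Lipschitz function with $\Box u\le0$ on a smooth
$m$-dimensional mean curvature flow in $P_r$. Suppose that the flow is
properly embedded near the support of $u$. Then
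$u(x_0,0)^2\le C(m)r^{-m-2}\iint_{P_r}u^2$.
\end{proposition}

To avoid the singularities of the flow $Y_t$ starting from $Y$, we use
elliptic regularization. Let $z$ be the last coordinate of
$\R^{n+1}\times\R$, and let $e=Dz$.

\begin{proposition}[\cite{ES,Ilmanen,White05}; see also
{\cite[Section~4]{HK}}]\label{prop:reg}
For each $\lambda>0$ there is $u_\lambda\in C^\infty(\overline\Omega)$,
positive in $\Omega$ and zero on $Y$, whose graph $\Sigma$ satisfies
$H=\lambda\langle\nu,e\rangle$ for the upward normal. Hence
$\Sigma_t=\Sigma-\lambda te$ is a mean curvature flow. As
$\lambda\to\infty$, the functions $u_\lambda/\lambda$ converge uniformly
to the arrival time of the level set flow of $Y$. For small $t>0$,
$\Sigma_t$ converges to $Y_t\times\R$ locally smoothly and with
multiplicity one.
\end{proposition}

\begin{lemma}\label{lem:mp}
Let $U\subset\R^{m+1}$ be open, and let a smooth function $\varphi$,
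restricted to $\R^{m+1}\setminus U$, have a local maximum at $x$ with
$D\varphi(x)\ne0$. If $\partial U$ is smooth and mean convex near $x$,
then the trace of $D^2\varphi(x)$ over $D\varphi(x)^\perp$ is nonpositive.
\end{lemma}

\begin{proof}
We have $x\in\partial U$ and $D\varphi=-|D\varphi|\nu$ at $x$. Therefore
$0\ge\Delta_{\partial U}\varphi=\tr_{\nu^\perp}D^2\varphi+H|D\varphi|$.
\end{proof}

\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}

We follow the moment iteration of \cite[Section~3]{Cheng} with two
changes. We replace $H$ by a bounded function of $H$, so that the mean
value inequality applies at the end. We also insert an exponential of
$\phi$ as a weight, which converts \eqref{eq:hypB} into a damping term
$\Lambda H^2$. Each gain of two powers then comes with a factor
$(\Lambda r^2)^{-1}$.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Replace $G$ by $(G-\epsilon)_+$ and let $\epsilon\downarrow0$ at the end.
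We may then assume that $\cD,\phi,Z$ are defined near the support of $G$,
which justifies the integrations by parts below. Set
\[
 \psi=\frac H{\sqrt{1+H^2}}\le\min\{1,H\},\qquad
 u=G^p\psi^q,\qquad 1\le q\le2m+7,
\]
with $p\ge2$ to be chosen. Constants $C_1$ depend only on $m$ and $K$,
and not on $p$.

\smallskip\noindent\emph{\textbf{The energy estimate.}}
By \eqref{eq:evol} and the hypotheses, on $\{G>0\}$ we have
$|\nabla\log\psi|^2\le K\cD$ and
\[
 \Box\psi^q\le(q\Lambda\psi^2+C_1\cD)\psi^q,\qquad
 \Box G^p\le-\Bigl(\frac p{K^2}\cD+\frac12|\nabla\log G^p|^2\Bigr)G^p.
\]
The product rule and Young's inequality give
\begin{equation}\label{eq:u}
 \Box u\le\Bigl(q\Lambda\psi^2-\frac14|\nabla\log u|^2
 -\Bigl(\frac p{K^2}-C_1\Bigr)\cD\Bigr)u.
\end{equation}
Let $0\le\eta\le1$ be an ambient cutoff that equals one on $P_{r/2}$,
vanishes near the parabolic boundary of $P_r$, and satisfies
$|\nabla\eta|^2+|\Box\eta|\le C_1r^{-2}$. Then $v=\eta^{q+1}u$ satisfies
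\begin{equation}\label{eq:v}
 \Box v\le\Bigl(q\Lambda H^2-\frac18|\nabla\log v|^2
 -\Bigl(\frac p{K^2}-C_1\Bigr)\cD\Bigr)v+C_1r^{-2}\eta^{q-1}u.
\end{equation}
Put $\Theta=e^{(q+1)\phi}$, so that $C_1^{-1}\le\Theta\le C_1$. The area
element decreases, so
\[
 \frac d{dt}\int\Theta v\le
 \int\Theta\,\Box v+\int\bigl(v\,\partial_t\Theta
 -\langle\nabla\Theta,\nabla v\rangle\bigr).
\]
We estimate $\partial_t\Theta$ by \eqref{eq:hypB}, integrate $\Div Z$ by
parts, and use \eqref{eq:hypC}. This bounds the last integral by
\[
 \int\Bigl(-(q+1)\Lambda H^2+\frac18|\nabla\log v|^2+C_1\cD\Bigr)\Theta v.
\]
Now fix $p=p(m,K)$ so large that all terms containing $\cD$ are absorbed,
here and in \eqref{eq:u}. With \eqref{eq:v} we obtain
\begin{equation}\label{eq:damped}
 \frac d{dt}\int\Theta v+\Lambda\int H^2\Theta v
 \le C_1r^{-2}\int_{M_t\cap B_r(x_0)}\eta^{q-1}u.
\end{equation}

\smallskip\noindent\emph{\textbf{Higher moments.}}
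Let $I_q=\iint_{P_r}\eta^{q-1}G^p\psi^q$. Integrating \eqref{eq:damped}
in time and using $\psi\le H$ gives
\[
 I_{q+2}\le C(\Lambda r^2)^{-1}I_q=C\Lambda^{-1/2}I_q.
\]
The slices are disjoint and move with speed $H$. Hence
$I_1\le K^p\iint_{P_r}H\le K^p|B_r|\le C$. After $m+3$ steps we reach
$I_{2m+7}\le C\Lambda^{-(m+3)/2}$.

\smallskip\noindent\emph{\textbf{The pointwise bound.}}
Take $q=2m+7$. By \eqref{eq:u}, $e^{-q\Lambda t}u$ is a subsolution of the
heat equation. Apply Proposition~\ref{prop:mean} at the scale
$\Lambda^{-1/2}\le r/2$. Since $u\le K^p$,
\[
 u(x_0,0)^2\le C\Lambda^{(m+2)/2}I_{2m+7}\le C\Lambda^{-1/2}.
\]
As $\psi(x_0,0)=2^{-1/2}$, the theorem follows with $c=1/(4p)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We extend $f$ by the heat equation along the regularized flow. By
\eqref{eq:bochner}, the inequality $\|dF\|\le H$ persists. This alone does
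not keep $F$ near $f(Y)$, as a multiply covered circle shows. We therefore
join each point to the boundary by a chain of points along which the
increments of $F$ are summable.

Where the flow is strongly collapsed, Theorem~\ref{thm:local} produces a
point that is twice as collapsed and has almost the same value of $F$.
Where it is noncollapsed, a blow-up argument produces a point at which
$\|dF\|/H$ is larger by a definite factor. Both processes must stop, and
in both the increments are bounded by a geometric series.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $m=n+1$. After halving $f$, we may assume that $\|df\|\le H/2$. Extend
$f$ to a smooth map $F_0$ on $\R^{n+1}\times\R$ that is independent of
$z$. Fix $t_1>0$ so small that the following hold: $Y_t$ is smooth for
$t\le2t_1$; $F_0$ maps these hypersurfaces into the $1$-neighborhood of
$f(Y)$; and $\|dF_0\|\le3H/4$ on $Y_{t_1}$.

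Constants $C$ depend only on $n$. Constants $C_*$ may depend on the data
$(Y,\cB,F_0,t_1)$, but not on $\lambda$. Every assertion below is made for
$\lambda$ sufficiently large, depending on the data. In an argument by
contradiction, we may thus choose $\lambda$ as large as we like for each
member of a sequence of data. Rescalings act on the flow and leave the
values of maps to $\cB$ unchanged.

\smallskip\noindent\emph{\textbf{The extension.}}
With $\Sigma$ as in Proposition~\ref{prop:reg}, put
\[
 \zeta=z-\lambda t_1,\qquad \Sigma'=\Sigma\cap\{\zeta\ge0\},\qquad
 V=-\lambda e^\top,\qquad \cL=\Delta+\langle V,\nabla\,\cdot\,\rangle.
\]
We identify $\Sigma$ with $\Sigma_t$ by translation. The heat equation
along the flow then becomes the heat equation of $\cL$, and $\Box=-\cL$
on time-independent functions. Direct computation gives
\begin{equation}\label{eq:L}
 \cL H=-|A|^2H,\qquad \cL\zeta=-\lambda,\qquad \Ric-\nabla V=-A^2.
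\end{equation}
Moreover, $\cL\varphi=\tr_{T\Sigma}D^2\varphi$ for a smooth ambient function
$\varphi$ independent of $z$. Let $\widehat\varphi$ be the $\cL$-harmonic
function on $\Sigma'$ with the same boundary values. Multiples of $\zeta$
are barriers, so
\begin{equation}\label{eq:barrier}
 |\widehat\varphi-\varphi|\le C\lambda^{-1}\zeta\,\sup_\Omega|D^2\varphi|.
\end{equation}

Define $F=\widehat{F_0}$ on $\Sigma'$ and $F=F_0$ on $\Sigma\setminus\Sigma'$.
Since $\Sigma$ is a graph over $\overline\Omega$, this is a continuous
extension of $f$. By Proposition~\ref{prop:reg}, it maps
$\Sigma\cap\{\zeta\le0\}$ into the $1$-neighborhood of $f(Y)$. It
therefore suffices to prove
\begin{equation}\label{eq:goal}
 \delta(x):=\dist\bigl(F(x),F(\partial\Sigma')\bigr)\le C
 \qquad(x\in\Sigma').
\end{equation}

For each fixed $b$, the piece $\Sigma\cap\{|\zeta|\le b\}$ converges
smoothly, after translation, to $Y_{t_1}\times[-b,b]$. By
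\eqref{eq:barrier}, $\|dF-dF_0\|\le C_*/\lambda$ on $\partial\Sigma'$.
Apply the maximum principle to $H$, and to $|\nabla\varphi|/H$ where
$\varphi$ is the composition of $F$ with a linear functional of norm one.
This gives
\begin{equation}\label{eq:gradient}
 H\ge\tfrac12\min_{Y_{t_1}}H,\qquad \|dF\|\le H
 \qquad\text{on }\Sigma\cap\{\zeta\ge-b\}.
\end{equation}

\smallskip\noindent\emph{\textbf{Concentration of the heat kernel.}}
For $\varphi\in C(\Sigma')$, let $T_s\varphi$ be the solution of
$\partial_s=\cL$ that equals $\varphi$ at $s=0$ and on $\partial\Sigma'$.
Then $T_s\varphi(x)=\int\varphi\,d\omega_{x,s}$ for a probability measure
$\omega_{x,s}$, and $T_sF=F$. Put $W_x=\|F-F(x)\|$. We claim that
\begin{equation}\label{eq:conc}
 T_sW_x(x)\le CH(x)\sqrt s+\varepsilon_\lambda,\qquad
 \varepsilon_\lambda=C_*\lambda^{-1/2}.
\end{equation}
This is an analogue of Bamler's concentration estimate for Ricci flow
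\cite{Bamler}. The proof borrows his sine and cosine variations, and
parametrizes paths by an angle as in the Maurey--Pisier argument
\cite{Pisier}.

The function
\[
 \cE(x,x',s)=\iint\|F(y)-F(y')\|\,d\omega_{x,s}(y)\,d\omega_{x',s}(y')
\]
is continuous and at most $C_*$. It satisfies
$\partial_s\cE=(\cL_x+\cL_{x'})\cE$ in the interior. For a path
$\gamma:[0,\pi/2]\to\Sigma$ from $x$ to $x'$, set
\[
 \cA_s(\gamma)=\int_0^{\pi/2}H(\gamma)\,S\,d\vartheta,\qquad
 S=\sqrt{|\dot\gamma|^2+2ms}.
\]
We show that
\begin{equation}\label{eq:action}
 \cE(x,x',s)\le\cA_s(\gamma)+\varepsilon_\lambda.
\end{equation}
The constant path then gives \eqref{eq:conc}, because
$T_sW_x(x)\le\cE(x,x,s)$ by Jensen's inequality.

Only paths with $\cA_s(\gamma)\le\sup\cE$ matter. By \eqref{eq:gradient},
they have length at most $C_*$ and stay in $\{\zeta>-b\}$ for a suitable
fixed $b$. They also satisfy $\|F(x)-F(x')\|\le\cA_s(\gamma)$, which is
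\eqref{eq:action} for $s=0$. Suppose next that $x'\in\partial\Sigma'$, so
that $\zeta(x)\le C_*$. For an auxiliary Euclidean norm on $\cB$, the
function $|F|^2$ is $\cL$-subharmonic. Hence \eqref{eq:barrier} gives
\[
 \int|F-F(x)|^2\,d\omega_{x,s}
 \le\widehat{|F_0|^2}(x)-|F(x)|^2\le C_*/\lambda.
\]
This proves \eqref{eq:action} when either endpoint is on the boundary,
and it fixes $\varepsilon_\lambda$.

If \eqref{eq:action} fails, then for small $\epsilon>0$ the function
$\cE-\inf_\gamma\cA_s(\gamma)-\epsilon s$ has a maximum with $s>0$ and
with $x,x'$ interior. The infimum is attained by a smooth path. Indeed, it
is the distance from $(x,0)$ to $(x',\pi/2)$ in the metric
$H^2(g+2ms\,d\vartheta^2)$, and $\vartheta$ is a regular parameter on a
minimizing geodesic because $\partial_\vartheta$ is a Killing field.

Let $e_1,\dots,e_m$ be a parallel orthonormal frame along $\gamma$. Vary
$\gamma$ by the exponential map along each of the fields
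$\cos\vartheta\,e_i$ and $\sin\vartheta\,e_i$. The former fix $x'$ and the
latter fix $x$. Add these $2m$ second variations to the first variation
along $V$. The terms with a factor $\sin\vartheta\cos\vartheta$ cancel.
At the maximum we find
\[
 (\cL_x+\cL_{x'})\cE\le\int_0^{\pi/2}
 \Bigl(S\,\cL H+\frac HS
 \bigl(m-(\Ric-\nabla V)(\dot\gamma,\dot\gamma)\bigr)\Bigr)d\vartheta.
\]
By \eqref{eq:L} and $|A\dot\gamma|\le|A|S$, the right side is at most
$\int mH/S\,d\vartheta=\partial_s\cA_s(\gamma)$. But
$\partial_s\cE=\partial_s\cA_s(\gamma)+\epsilon$ at the maximum. This
contradiction proves \eqref{eq:action}.

\smallskip\noindent\emph{\textbf{A measure of collapsing.}}
Let $\Sigma^+=\Sigma$ and $\Sigma^-=\Sigma\cup(Y\times\R)$. For
$x\in\Sigma'$ and $\sigma=\pm$, define the continuous functions
\[
 \mu_\sigma(x)=\sup_{y\in\Sigma^\sigma\setminus\{x\}}
 \frac{2\sigma\langle x-y,\nu(x)\rangle}{|x-y|^2},\qquad
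 Q=\max\Bigl\{\frac{\mu_+}H,\ \frac{\mu_-}H,\ \frac{16|A|^2}{H^2}\Bigr\}.
\]
The two open balls of radius $1/(QH)\le C_*$ tangent to $\Sigma$ at $x$
lie in $\Omega\times(0,\infty)$, one below $\Sigma$ and one above.

Let $\fq$ be one of the three entries in $Q$, and let $\ell=\log\fq$.
We claim that, in the interior of $\Sigma'$ where $\fq>\max\{64,Q/4\}$,
there are $\cD$, $Z$ and a constant $\beta\in\{0,\pm4\}$ such that
\begin{equation}\label{eq:structure}
\begin{gathered}
 \Box\ell\le-\cD+C|\nabla\ell|^2,\qquad
 \fq H^2\le C\cD+\Div Z+\beta\,\partial_t\ell,\\
 |\nabla\ell|^2+|\nabla\log H|^2+|Z|^2\le C\cD.
\end{gathered}
\end{equation}

First let $\fq=16|A|^2/H^2$, so that $|A|>2H$. Write
$J=|\nabla A|^2/|A|^2$. Since $\nabla A$ is totally symmetric, equality
in Kato's inequality with $\nabla A\ne0$ forces $A$ to have rank one. This
is impossible when $|A|\ge2|H|$. By compactness,
$|\nabla\log|A||^2\le(1-2c)J$ for some $c=c(n)>0$. Hence
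\[
 \tfrac12\Box\ell=-J+2|\nabla\log|A||^2-|\nabla\log H|^2
 \le-2cJ+\langle\nabla\log|A|,\nabla\ell\rangle
 \le-cJ+C|\nabla\ell|^2.
\]
Simons' identity $\Delta A=\nabla^2H+HA^2-|A|^2A$ gives
\[
 \tfrac12|A|^4\le|A|^4-H\tr A^3
 =\Div\bigl(A\nabla H-|A|\nabla|A|\bigr)+|\nabla A|^2-|\nabla H|^2.
\]
Dividing by $|A|^2$ yields \eqref{eq:structure} with
\[
 \cD=cJ+|\nabla\ell|^2,\qquad
 Z=32|A|^{-2}\bigl(A\nabla H-|A|\nabla|A|\bigr),\qquad \beta=0.
\]

Now let $\fq=\mu/H$ with $\mu=\mu_\sigma$. Then $H<\mu$ and
$|A|^2<H\mu/4$, so $|A|<\mu/2$. We repeat the two-point computation of
Andrews \cite{Andrews} and Brendle \cite{Brendle}, allowing for the static
hypersurface $Y\times\R$. Since $\mu>|A|$, the supremum is attained at
points $y$ that stay away from $x$. Thus $\mu$ is locally semiconvex, and
it suffices to work at points where it is twice differentiable. Also
$|x-y|\le2/\mu\le C_*$, so $y\notin\partial\Sigma$.

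Let $e_i$ be principal directions at $x$ with curvatures $\kappa_i$, and set
\[
 w=x-y,\qquad \xi_i=\frac{2\langle w,e_i\rangle}{|w|^2},\qquad
 \Phi=\tfrac12\mu|w|^2-\sigma\langle w,\nu\rangle.
\]
The two-point function $\Phi$ is nonnegative and vanishes at $(x,y)$.
The outward normal of the touching ball at $y$ is
$\mathbf n=\sigma\nu-\mu w$. This is the reflection of $\sigma\nu$ in
$w^\perp$, so the vectors $e_i-\xi_iw$ form an orthonormal tangent frame
at $y$. The vanishing of $\nabla_x\Phi$ and of $\Phi$ gives
\begin{equation}\label{eq:first}
 \nabla_i\mu=-(\mu-\sigma\kappa_i)\xi_i,\qquad
 4|w|^{-2}=\mu^2+|\xi|^2.
\end{equation}

Let $\partial_i$ move $x$ and $y$ along geodesics with velocities $e_i$
and $e_i-\xi_iw$. Then $\partial_iw=\xi_iw$ and
$(\partial_t-\sum\partial_i^2)w=-a\mathbf n$. Here $a=0$ if $y\in\Sigma$,
and otherwise $a>0$ is the mean curvature of $Y$. Using \eqref{eq:evol}
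and \eqref{eq:first}, we obtain
\[
 0\ge\Bigl(\partial_t-\sum\partial_i^2\Bigr)\Phi
 =a+\tfrac12|w|^2\Bigl(\Box\mu-|A|^2\mu
 +2\sum(\mu-\sigma\kappa_i)\xi_i^2\Bigr).
\]
Since $\mu-\sigma\kappa_i\le3\mu/2$, this implies
$\Box\log\mu\le|A|^2-\frac13|\nabla\log\mu|^2$. Therefore
\[
 \Box\ell\le-\cD,\qquad
 \cD:=\tfrac13|\nabla\log\mu|^2+|\nabla\log H|^2.
\]
The velocity of $y$ is either $-\sigma H(y)\mathbf n$ or zero. So
$\partial_t\Phi=0$ and \eqref{eq:first} give
\[
 \sigma\,\partial_t\mu\ge\tfrac12H\mu^2-\tfrac12H|\xi|^2
 +\langle\xi,\nabla H\rangle.
\]
As $|\xi|\le2|\nabla\log\mu|$ and $H<\mu$, we get
$\sigma\,\partial_t\log\mu\ge\frac12H\mu-C\cD$. Finally,
$\partial_t\log H=\Delta\log H+|\nabla\log H|^2+|A|^2$, and hence
\[
 \fq H^2=H\mu\le C\cD+4\sigma\Delta\log H+4\sigma\,\partial_t\ell.
\]
This proves \eqref{eq:structure} with $Z=4\sigma\nabla\log H$ and
$\beta=4\sigma$.

By \eqref{eq:structure}, we can fix $N=N(n)\ge1$ such that
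\begin{equation}\label{eq:power}
 \Box\fq^N\le-\fq^N\cD
\end{equation}
in all three cases. If $\max_{\Sigma'}Q>64$, the strong maximum principle
shows that $Q$ is constant near any interior maximum point. The maximum is
then attained on $\partial\Sigma'$. By Proposition~\ref{prop:reg},
\begin{equation}\label{eq:Qmax}
 Q\le C_*\qquad\text{on }\Sigma'.
\end{equation}

\smallskip\noindent\emph{\textbf{Collapsed points.}}
We claim that there are constants $Q_0\ge128$ and $C_0$, depending only
on $n$, such that
\begin{equation}\label{eq:collapsed}
 Q(x)\ge Q_0\quad\Longrightarrow\quad\delta(x)\le C_0.
\end{equation}
Let $\Lambda=Q(x)=\fq(x)\ge Q_0$ and $r=\Lambda^{-1/4}$. Rescale so that
$H(x)=1$. With $C$ as in \eqref{eq:conc}, put
$\epsilon=2^{N+2}(Cr+\varepsilon_\lambda)$. We first show that
\begin{equation}\label{eq:step}
 W_x(x')\le\epsilon\quad\text{for some }
 x'\in\partial\Sigma'\cup\{Q\ge2\Lambda\}.
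\end{equation}

Suppose not, and let $h(\cdot,t)=\epsilon^{-1}T_{t+r^2}W_x$. Then
$\Box h=0$, and $h(x,0)\le2^{-N-2}$ by \eqref{eq:conc}. Jensen's
inequality gives $h\ge W_x/\epsilon$, so $h>1$ on
$\partial\Sigma'\cup\{Q\ge2\Lambda\}$. Define
\[
 G=\Bigl((\fq/\Lambda)^N-\tfrac12-2^Nh\Bigr)_+\quad\text{on }\{Q<2\Lambda\},
\]
and $G=0$ elsewhere. Then $G$ vanishes near
$\partial\Sigma'\cup\{Q\ge2\Lambda\}$, and $G(x,0)\ge1/4$. On $\{G>0\}$
we have $\Lambda/2<\fq\le Q<2\Lambda$. By \eqref{eq:structure} and
\eqref{eq:power}, Theorem~\ref{thm:local} applies to the translates of
$\Sigma'$, with $K=K(n)$, the field $2Z$, and
$\phi=-2\beta\log(\fq/\Lambda)$. It gives $G(x,0)\le CQ_0^{-c}$. This is a
contradiction for large $Q_0$, and \eqref{eq:step} follows.

Apply \eqref{eq:step} repeatedly. The value of $Q$ at least doubles at each
step until we reach $\partial\Sigma'$. By \eqref{eq:Qmax}, this takes at
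most $C_*$ steps. Hence
\[
 \delta(x)\le C\sum_{k\ge0}(2^kQ_0)^{-1/4}+C_*\varepsilon_\lambda,
\]
which proves \eqref{eq:collapsed} for large $\lambda$.

\smallskip\noindent\emph{\textbf{A curvature estimate.}}
We next show that there is $\rho=\rho(n)>0$ with the following property.
\begin{itemize}
\item[$(*)$] Suppose that $\delta(x)\ge C_0+2$. Move $x$ to the origin and
rescale so that $H(x)=\rho$. Then, in coordinates adapted to $T_x\Sigma$,
each $\Sigma_t\cap(B_2^m\times(-2,2))$ with $-4\le t\le0$ is the graph of
a single function on $B_2^m$ with $C^2$ norm at most one.
\end{itemize}
We adapt the half-space argument of White \cite{White00} and
Haslhofer--Kleiner \cite{HK}. Noncollapsing is not known on a whole
parabolic ball, so we use the heat kernel to find enough noncollapsed
points.

Take a sequence of counterexamples with $\rho\to0$. Let
$\cK_t\subset\Omega\times\R$ be the open region below $\Sigma_t$. By
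\eqref{eq:collapsed}, the two tangent balls at the origin have radii
tending to infinity. Thus $\cK_0$ and its complement converge locally to
complementary half-spaces.

Fix $s>0$. We have
\[
 \int W_x\,d\omega_{x,s}\to0,\qquad
 \int H\,d\omega_{x,s}\le\rho,\qquad
 \int_{\Sigma'\setminus\partial\Sigma'}|y+\lambda se|^2\,d\omega_{x,s}(y)
 \le2ms,
\]
where $\lambda$ now denotes the rescaled speed. The first statement is
\eqref{eq:conc}, and the second follows from $\cL H\le0$. The third follows
by comparison with the nonnegative caloric function $|X|^2+2m(t+s)$, where
$X$ is the position vector. By Markov's inequality, there is $y$ with
\[
 W_x(y)<1,\qquad H(y)\le4\rho,\qquad |y+\lambda se|^2\le8ms.
\]
Then $\delta(y)>C_0$, so $Q(y)<Q_0$. Thus $\Sigma_{-s}$ has tangent balls
on both sides, with radii tending to infinity, at a point within bounded
distance of the origin. Along a subsequence, $\cK_{-s}$ and its complement
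also converge to half-spaces. We have $\cK_0\subset\cK_{-s}$. Conversely,
the inner ball at time $-s$ loses only $o(1)$ of its radius by time zero,
and it stays in $\cK_t$ by the avoidance principle. The limiting
half-spaces therefore agree. By monotonicity, $\Sigma_t$ converges to a
fixed hyperplane in the local Hausdorff sense, uniformly for
$-s\le t\le0$.

We check that $\Omega\times\R$ eventually contains every bounded set.
Normalize the two tangent balls at the origin to have radius one, and write
points as $(y',y_0)\in\R^m\times\R$. Near the origin, the complement $E$ of
$\Omega\times\R$ lies in $\{|y_0|\le|y'|^2\}\setminus\{0\}$. Suppose that
$E$ meets $B_{c/2}$, where $c=c(n)$ is small. Then
$\varphi=2my_0^2-|y'|^2$ attains its maximum over $E\cap\overline B_c$
inside $B_c$. There $D\varphi$ is nonzero and almost parallel to $\R^m$.
So $D^2\varphi$ has positive trace over $D\varphi^\perp$, contrary to
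Lemma~\ref{lem:mp}. Hence $B_{c/2}\subset\Omega\times\R$ in this
normalization, as required.

Extend $\nu$ to $\Omega\times\R$ by vertical translation, so that
$\Div\nu=H>0$. Let $D$ be a ball in the limiting hyperplane. The
divergence theorem on $(D\times[-\epsilon,\epsilon])\setminus\cK_t$ gives,
far enough along the sequence,
\[
 |\Sigma_t\cap(D\times[-\epsilon,\epsilon])|\le|D|+2\epsilon|\partial D|.
\]
Since $\epsilon$ is arbitrary, the localized Gaussian density ratios are
at most $1+o(1)$. By White's local regularity theorem \cite{White05}, the
flows converge smoothly to the hyperplane with multiplicity one. This
contradiction proves $(*)$. Interior parabolic estimates now give
\begin{equation}\label{eq:derivs}
 |\nabla^kA|\le C(n,k)H^{k+1}\qquad\text{on }\{\delta\ge C_0+2\}.
\end{equation}

\smallskip\noindent\emph{\textbf{Noncollapsed points.}}
Let $\alpha=\|dF\|/H\le1$. We claim that there is $R=R(n)$ with the
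following property. If $\delta(x)\ge C_0+R+2$ and $\alpha(x)>0$, then some
$x'\in\Sigma'$ satisfies
\begin{equation}\label{eq:growth}
 W_x(x')\le R\,\alpha(x),\qquad \alpha(x')\ge(1+R^{-1})\,\alpha(x).
\end{equation}

Otherwise, take counterexamples $x_j$ with $R=j$, normalized by $x_j=0$
and $H(x_j)=1$. Choose $\lambda$ so large that the distance from $x_j$ to
the original hyperplane $\{z=0\}$ tends to infinity. Put
\[
 F_j=\frac{F-F(x_j)}{\alpha(x_j)},\qquad
 U_j=\{x\in\Sigma':\|F_j(x)\|\le j\}.
\]
On $U_j$ we have $\|dF_j\|\le(1+1/j)H$ and $\delta\ge C_0+2$. In
particular, $U_j$ misses $\partial\Sigma'$, and $\|F_j\|\le j/2$ on the ball
of radius $j/4$ about $x_j$ in the metric $H^2g$.

Consider the graph given by $(*)$ at a point of this ball, restricted to
$B_1^m\times[-1,0]$. Going back in time, as long as its slices stay in
$U_j$, they satisfy $\|dF_j\|\le C$. Testing the heat equation against a
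fixed bump function shows that a weighted spatial mean of $F_j$ moves with
speed at most $C$. So $F_j$ oscillates by at most $C$. By continuity, the
whole graph lies in $U_j$ when $j$ is large.

Let $\varphi_j$ be the composition of $F_j$ with a functional of norm one,
chosen so that $|\nabla\varphi_j|(x_j)=1$. By $(*)$ and \eqref{eq:derivs},
a subsequence converges in the pointed smooth sense to a connected immersed
hypersurface $M_\infty$ with a function $\varphi$. The limit has $H>0$ and
is complete in $H^2g$. Each of its points has a backward parabolic
neighborhood on which $\Box\varphi=0$ and $|\nabla\varphi|\le H$. Equality
holds at the base point. By \eqref{eq:evol}, \eqref{eq:bochner} and the
strong maximum principle, the equality set is open and closed in
$M_\infty$. Hence, with $v=\nabla\varphi/|\nabla\varphi|$,
\[
 \nabla\varphi=Hv,\qquad \nabla v=0,\qquad |Av|=|A|.
\]
It follows that $A=Hv\otimes v$. The tangent vectors orthogonal to $v$
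therefore form a fixed subspace $\R^{m-1}$. Since $\nabla^2\varphi$ is
symmetric, $H$ is constant in these directions. By completeness, the image
of $M_\infty$ contains $\Gamma\times\R^{m-1}$, where $\Gamma:\R\to\R^2$ is
the integral curve of $v/H$ through the base point. This curve has
positive curvature and is parametrized by its turning angle $\theta$.
Along it,
\begin{equation}\label{eq:angle}
 d\varphi/d\theta=1.
\end{equation}

We show that $\Gamma$ closes up. Pass to a local Hausdorff limit $E$ of
the complements $E_j$ of the regions $\cK_0$. Let $E^*\subset\R^2$ be the
closure of the projection of $E$. Then $\Gamma\subset E^*$. By
\eqref{eq:collapsed}, the open inner tangent discs of $\Gamma$ of radius
$1/(Q_0H)$ miss $E^*$. They lie in one component $O$ of $\R^2\setminus E^*$.

Suppose that $O$ is not convex. Since $O\times O$ is connected, some
segment with endpoints in $O$ meets $E^*$ and is a limit of segments
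contained in $O$. Use one of the latter as the base of a thin rectangle
$[0,L]\times[0,\tau]$. We can arrange that its base and its two lateral
sides lie in $O$, and that it contains the projection of a point
$\bar y\in E$ at height less than $\tau/4$. On $\R^2\times\R^{m-1}$, put
\[
 \chi(y_1,y_2,y'')=-y_2+\epsilon(y_1^2+y_2^2)-\epsilon^2|y''-\bar y''|^2.
\]
Then $\chi(\bar y)>-\tau/4$. For small $\epsilon$, we have $\chi<-\tau/2$
over the top side, and also over the whole rectangle when $|y''|$ is
large. So $\chi|_{E_j}$ has a local maximum over the rectangle for large
$j$, at bounded distance from the origin. There $D\chi\ne0$, and the trace
of $D^2\chi$ over any hyperplane is at least
$2\epsilon-2(m-1)\epsilon^2>0$. This contradicts Lemma~\ref{lem:mp}.

Thus $O$ is convex, and every tangent line of $\Gamma$ supports it. The
function $\langle\Gamma(2\pi)-\Gamma(\theta),\nu(\theta)\rangle$ is
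therefore nonpositive. It vanishes at $\theta=0$, since the supporting
lines at $0$ and $2\pi$ coincide. Its derivative vanishes there as well,
so $\Gamma(2\pi)=\Gamma(0)$. The points of $\Sigma$ that approximate
$\Gamma(2\pi)$ then converge to $x_j$ in space. By $(*)$ they lie on the
same local graph, so the values of $\varphi_j$ there tend to zero. By
\eqref{eq:angle}, they tend to $2\pi$. This contradiction proves
\eqref{eq:growth}.

\smallskip\noindent\emph{\textbf{Conclusion.}}
Let $\alpha(x)>0$. Starting from $x_0=x$, apply \eqref{eq:growth} as long
as $\delta(x_k)\ge C_0+R+2$. The numbers $\alpha(x_k)\le1$ grow
geometrically. So the process stops, and $\sum\alpha(x_k)\le R+1$. Hence
\[
 \delta(x)\le C_0+R+2+R(R+1).
\]
On the open set where this inequality fails, we therefore have $dF=0$.
Each component of that set is then closed as well as open, and it misses
$\partial\Sigma'$. Since every component of $\Sigma'$ has boundary, the
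set is empty. This proves \eqref{eq:goal} and the theorem.
\end{proof}

\section{Applications to filling and topology}\label{sec:appl}

\begin{proof}[Proof of Theorem~\ref{thm:fill}]
Let $d$ be the distance of a Riemannian metric $\tilde g\le H^2g$ on $Y$.
Partition $Y$ into finitely many Borel sets $S_i$ of diameter at most one,
and pick $y_i\in S_i$. Choose smooth functions $f_i$ with
$|f_i-d(y_i,\cdot)|\le1$ and $|\nabla f_i|_g\le2H$. The map
\[
 f(y)=\sum_if_i(y)\mathbf 1_{S_i}
\]
takes values in a finite-dimensional subspace of $L^\infty(Y)$. It
satisfies $\|df\|\le2H$ and $\|f-\iota\|\le2$. By Theorem~\ref{thm:main},
it has an extension $F$ to $\overline\Omega$ with values within distance
$C(n)$ of $\iota(Y)$. Together with the linear homotopy from $\iota$ to
$f$, this fills $\iota(Y)$. Thus $\FillRad(Y,\tilde g)\le C(n)$. Now take
$\tilde g=H^2g$ and $\tilde g=(\min H)^2g$.
\end{proof}

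\begin{proof}[Proof of Corollary~\ref{cor:top}]
For (1), use the map $F$ just constructed with $\tilde g=H^2g$, and
measure lengths in this metric. Triangulate $\overline\Omega$ so finely
that $F$ oscillates by at most one on each simplex and the edges in $Y$
have length at most one. Send each vertex $a$ to a point $y_a\in Y$ with
$\|F(a)-\iota(y_a)\|\le C$, taking $y_a=a$ if $a\in Y$. Send the edges in
$Y$ to themselves, and all other edges to minimizing geodesics.

The boundary of each triangle is then mapped to a closed curve of length at
most $C$. An edge loop in $Y$ that is null-homotopic in $\overline\Omega$
is homotopic, in the $1$-skeleton, to a product of conjugates of boundaries
of triangles. Applying our map expresses it in $\pi_1(Y)$ as a product of
conjugates of these short curves.

It remains to arrange that the short curves lie in the kernel. For this we
control the homotopy classes of the paths joining $a$ to $y_a$, as follows.
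Let $\widetilde\Omega$ be the universal cover of $\overline\Omega$, and let
$\widetilde Y$ be its boundary. The kernel is the fundamental group of a
component of $\widetilde Y$. The preceding paragraph shows that it is
contained in the normal subgroup of $\pi_1(Y)$ generated by curves with
$\int H\,ds\le C$. This containment is the sense in which ``normally
generated'' is meant in (1); we do not claim that each short curve lifts
to $\widetilde Y$. If the kernel is nontrivial, one of these curves is
noncontractible in $Y$, which gives the systolic bound.

For (2), embed $T$ isometrically in a Euclidean space $\cB$. Apply
Theorem~\ref{thm:main} to $f/\varepsilon$. This extends $f$ with values
within distance $C(n)\varepsilon$ of $T$. For small $\varepsilon$, compose
the extension with the nearest point projection to $T$. For a unit sphere
it suffices that $C(n)\varepsilon<1$.
\end{proof}

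\bigskip
\noindent\textbf{Note on Corollary~\ref{cor:top}(1).}
The statement proved is that the kernel of
$\pi_1(Y)\to\pi_1(\overline\Omega)$ is \emph{contained in} the normal
subgroup generated by closed curves with $\int_\gamma H\,ds\le C(n)$.
We have not proved that these curves can be chosen in the kernel. The
systolic bound uses only the containment, and no other result depends on
this point.

\end{document}
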